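\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[centering,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\K}{\Delta}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Defn}[1]{\textbf{#1}}
\DeclareMathOperator{\Lk}{lk}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}

\title[Propagation from short cycles]{Higher chordality: propagation from short cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the propagation theorem of Adiprasito, Nevo and Samper to complexes in which only the short cycles are known to decompose. We find the exact length at which propagation sets in. From this length on, the Leray number is at most doubly logarithmic in the number of vertices; below it, the Leray number can grow linearly, and we determine the optimal rate. In particular, a monomial ideal in $n$ variables with property $N_{d,d}$ has regularity $O_d(\log\log n)$. This is new already for edge ideals.
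\end{abstract}

\maketitle

\section{Introduction}

The clique complex of a chordal graph has no homology in positive dimensions: a condition on $1$-cycles controls the cycles of every higher dimension. This fact underlies Fr\"oberg's theorem on linear resolutions \cite{Fr}, and Adiprasito, Nevo and Samper extended it to simplicial complexes.

In their terminology, a \emph{decomposition} of an $\ell$-cycle $z$ of a complex $\K$ writes $z$ as a linear combination of boundaries of $(\ell+1)$-simplices, each boundary lying in $\K$ and using only vertices of $z$. The complex is \emph{decomposition $\ell$-chordal} if all its $\ell$-cycles have a decomposition. It is \emph{$k$-Leray} if no induced subcomplex has reduced homology in a dimension $\ge k$, and the least such $k$ is the \emph{Leray number} $L(\K)$.

\begin{thm}[\cite{ANS}]\label{thm:ANS}
If $\K$ has no missing faces of dimension $>k$ and is decomposition $\ell$-chordal for $k\le\ell\le 2k-1$, then $\K$ is $k$-Leray.
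\end{thm}

The range of dimensions cannot be shortened \cite{ANS}. However, the hypothesis involves cycles with arbitrarily many vertices, and we ask what happens if only short cycles are tested. For integers $k,p\ge1$, call $\K$ \Defn{$(k,p)$-chordal} if
\begin{enumerate}
\item for $k\le \ell\le 2k-1$, every $\ell$-cycle with at most $\ell+1+p$ vertices has a decomposition, and
\item no missing face of $\K$ has dimension $>k$.
\end{enumerate}
The $(1,p)$-chordal complexes are the flag complexes without induced cycles of length $4,\dots,p+2$, cf.\ \cite{EGHP}. If the Stanley--Reisner ideal is generated in degree $d=k+1$, then $(k,p)$-chordality over a field is property $N_{d,p}$: the resolution of the ideal is linear for $p-1$ steps. Over a field, $L(\K)$ is the regularity of the Stanley--Reisner ring.

Several results bear on this question. Let $t_a$ be the largest degree of a minimal $a$-th syzygy of the quotient by a monomial ideal. As observed in \cite{ANS}, Theorem~\ref{thm:ANS} follows from the inequality $t_a\le t_{a-1}+t_1$ of Herzog and Srinivasan \cite{HS}. Adiprasito, Bj\"orner, Hakavuori, Margaritis and Welker \cite{ABHMW} have since proved full subadditivity, $t_{a+b}\le t_a+t_b$. For a $(k,p)$-chordal complex on $n$ vertices this gives
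\begin{equation}\label{eq:old}
L(\K)\ \le\ \frac{k}{k+p}\,n+k,
\end{equation}
which is linear in $n$ for every fixed $p$. For $p=2$ and ideals generated in degree $k+1$, Dao and Vu \cite{DV} proved a bound with the same leading term and showed that it is attained when $k$ is even. Dao and Eisenbud \cite{DE} gave a sharp regularity bound for primary monomial ideals with property $N_{d,p}$.

More is known for $k=1$. Dao, Huneke and Schweig \cite{DHS} proved that $L(\K)=O(\log n)$ once $p\ge2$. They asked for similar bounds in higher degree, and noted that $p=2$ does not suffice for cubics \cite[Question 6.2 and Discussion 6.3]{DHS}. Constantinescu, Kahle and Varbaro \cite{CKV} improved the bound for $k=1$ to $O(\log\log n)$, provided that $\K$ has homology in its top dimension or is Cohen--Macaulay.

Our main theorem gives a doubly logarithmic bound for every $k$, with no such proviso.

\begin{thm}[Propagation from short cycles]\label{thm:main}
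For every $k\ge1$ there is an integer $c_k$ with the following property. Let $p\ge k+1$ and $s\ge0$ be integers, and let $\K$ be a $(k,p)$-chordal complex on at most $p^{2^s}$ vertices. Then $\K$ is $(k+c_ks)$-Leray, and hence decomposition $\ell$-chordal for all $\ell\ge k+c_ks$.
\end{thm}

The case $s=0$ is Theorem~\ref{thm:ANS}. At the other extreme, $p=k+1$, we test only cycles with at most $3k+1$ vertices and obtain $L(\K)=O_k(\log\log n)$. The threshold $p\ge k+1$ is exact, and we determine the growth for all smaller $p$ as well.

\begin{thm}\label{thm:below}
Let $1\le p\le k$ and $e=\lfloor k/p\rfloor+1$. The largest Leray number of a $(k,p)$-chordal complex on $n$ vertices is
\[\Big(1-\frac1e\Big)n+O_k(\log n).\]
\end{thm}

So the leading term of \eqref{eq:old} is optimal only when $p$ divides $k$. Both theorems reflect a rounding phenomenon for the shifts of arbitrary monomial ideals.

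\begin{thm}\label{thm:shifts}
For all $d,p\ge1$ there is a constant $c$ with the following property. If a monomial ideal is generated in degrees $\le d$ and satisfies $t_p<(e+1)p$ for an integer $e\ge1$, then for all $a\ge1$
\[t_a\ \le\ ea+c\log_2(2a).\]
If $e=1$, then moreover $t_a\le a+c\log_2\log_2(4a)$.
\end{thm}

Subadditivity bounds the slope of the sequence $(t_a)$ by $t_p/p$, whereas Theorem~\ref{thm:shifts} bounds it by $\lfloor t_p/p\rfloor$. For comparison, Abedelfatah \cite{Ab} recently proved that $t_{p+b}\le t_p+\lceil(d-\frac12)b\rceil$ when the generators have degrees between $d'$ and $d$ and $t_p<d'p$. Under that hypothesis we obtain the slope $d'-1$.

Our constants are large, and we do not optimize them. The logarithmic and doubly logarithmic terms cannot in general be replaced by constants (Remarks~\ref{rem:unbounded} and \ref{rem:error}), but we do not know their true order.

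Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:short} translates $(k,p)$-chordality into a bound on shifts. Section~\ref{sec:frames} introduces \emph{frames}, a variant of Yolov's semi-matchings \cite{Yo}. In Section~\ref{sec:prop} we prove Theorem~\ref{thm:main}; the main step is Proposition~\ref{prp:reduction}, which finds high-dimensional homology on few vertices in a complex with few facets. Theorems~\ref{thm:below} and \ref{thm:shifts} are proved in Section~\ref{sec:below}.

\section{Basic notation}\label{sec:notation}

A \Defn{complex} $\K$ on a finite ground set $V$ is a family of subsets of $V$ that is closed under taking subsets. Elements of $V$ need not be faces. A \Defn{facet} is a maximal face, and $f(\K)$ is the number of facets. A \Defn{nonface} is a subset of $V$ not in $\K$, and a \Defn{missing face} is a minimal nonface. We say that $\K$ has \Defn{degree $\le d$} if each missing face has at most $d$ elements. We omit the braces around singletons.

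For $W\subseteq V$, the \Defn{induced subcomplex} $\K_{|W}$ has ground set $W$ and consists of the faces contained in $W$. For $C\subseteq V$, the \Defn{deletion} and the \Defn{link} are
\[\K-C=\{F\in\K: C\not\subseteq F\}\quad\text{and}\quad \Lk_C\K=\{F\subseteq V\setminus C: F\cup C\in\K\},\]
on the ground sets $V$ and $V\setminus C$ respectively. For disjoint $C,W\subseteq V$, the \Defn{minor} $\K[C;W]$ is $(\Lk_C\K)_{|W}$. Two facts follow directly from the definition.
\begin{enumerate}
\item[(M1)] Each missing face of $\K[C;W]$ equals $E\setminus C$ for a missing face $E\subseteq C\cup W$ of $\K$. In particular, minors of a complex of degree $\le d$ have degree $\le d$.
\item[(M2)] Each facet of $\K[C;W]$ equals $F\cap W$ for a facet $F\supseteq C$ of $\K$.
\end{enumerate}

Homology is reduced, with coefficients in a fixed nonzero commutative ring. No constant will depend on this ring. The complex $\{\emptyset\}$ has homology in dimension $-1$. The void complex, which has no faces, is acyclic; it occurs only as a link or minor taken at a nonface. For $a\ge0$, the \Defn{maximal shift} is
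\[t_a(\K)=\max\{|W|:\ W\subseteq V,\ \Ht_{|W|-a-1}(\K_{|W})\ne0\},\]
with $\max\emptyset=-\infty$. Thus $t_0(\K)=0$ and $L(\K)=\max_a(t_a(\K)-a)$. Passing to an induced subcomplex does not increase $t_a$.

Whenever we speak of ideals, the coefficients form a field $\mathbb F$. For a proper monomial ideal $I$ in a polynomial ring $R$ over $\mathbb F$, the number $t_a$ is the top degree of $\Tor^R_a(R/I,\mathbb F)$. For Stanley--Reisner ideals the two definitions agree, by Hochster's formula. Polarization turns any monomial ideal into a Stanley--Reisner ideal with the same graded Betti numbers. See \cite{HH} for both facts.

\section{Resolution and decomposition of short cycles}\label{sec:short}

Let $T\subseteq V$ be nonempty. The chain complex of $\K$ modulo that of $\K-T$ is the chain complex of $\Lk_T\K$, shifted by $|T|$. This gives the exact sequence
\begin{equation}\label{eq:les}
\Ht_j(\K-T)\longrightarrow \Ht_j(\K)\longrightarrow \Ht_{j-|T|}(\Lk_T\K)\longrightarrow \Ht_{j-1}(\K-T),
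\end{equation}
which is our only homological tool. Its first consequence is standard, cf.\ \cite{KM}.

\begin{lem}[Links Lemma]\label{lem:links}
Let $W\subseteq V$.
\begin{enumerate}
\item[\rm(i)] If $\Ht_j(\K)\neq0$, then $\Ht_{j-|C|}(\K[C;W])\ne0$ for some $C\subseteq V\setminus W$.
\item[\rm(ii)] If $\Ht_j(\K[C;W])\neq0$, then $\Ht_{j+|C'|}(\K_{|W\cup C'})\ne0$ for some $C'\subseteq C$. In particular, $t_a(\K)\ge|W|$ for $a=|W|-j-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $v\in V\setminus W$, one of $\Ht_j(\K_{|V\setminus v})$ and $\Ht_{j-1}(\Lk_v\K)$ is nonzero by \eqref{eq:les}. Use induction on $|V\setminus W|$.

(ii) For $v\in C$, the minor $\K[C;W]$ is the link of $v$ in $\K[C\setminus v;W\cup v]$. By \eqref{eq:les}, one of $\Ht_{j+1}(\K[C\setminus v;W\cup v])$ and $\Ht_j(\K[C\setminus v;W])$ is nonzero. Use induction on $|C|$.
\end{proof}

Next comes the inequality of Herzog and Srinivasan \cite{HS}. We include a proof that works for all coefficients.

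\begin{lem}\label{lem:HS}
If $\K$ has degree $\le d$, then $t_a(\K)\le t_{a-1}(\K)+d$ for $a\ge1$. Consequently $t_a(\K)\le da$, and $\Ht_{r-1}(\K)\neq0$ implies $r\le(1-\frac1d)|V|$.
\end{lem}

\begin{proof}
We may assume that some $W$ attains $t_a(\K)$. Put $j=|W|-a-1$. Since $W\neq\emptyset$ and $\K_{|W}$ is not acyclic, $W$ contains a missing face $E$. Choose $C\subseteq E$ maximal with $\Ht_{j-|C|}(\K[C;W\setminus C])\neq0$. As $\Lk_E\K$ is void, there is an element $v\in E\setminus C$. Put $W'=W\setminus(C\cup v)$. By maximality and \eqref{eq:les}, we have $\Ht_{j-|C|}(\K[C;W'])\ne0$. Now $j-|C|=|W'|-(a-1)-1$, so the Links Lemma gives $t_{a-1}(\K)\ge|W'|\ge|W|-d$.

For the last assertion, take $a=|V|-r$. Then $|V|\le t_a(\K)\le d(|V|-r)$.
\end{proof}

The second proof of Theorem~\ref{thm:ANS} in \cite{ANS} now adapts to short cycles.

\begin{lem}\label{lem:translate}
A complex $\K$ of degree $\le k+1$ is $(k,p)$-chordal if and only if $t_a(\K)\le a+k$ for all $a\le p$.
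\end{lem}

\begin{proof}
Let $\ell\ge k$. An $(\ell+1)$-simplex whose boundary lies in $\K$ is a face of $\K$. Hence an $\ell$-cycle has a decomposition exactly when it has a \emph{resolution}, that is, when it bounds in the subcomplex induced on its vertices. So $(k,p)$-chordality means that
\begin{equation}\label{eq:window}
\Ht_\ell(\K_{|W})=0\quad\text{whenever } k\le\ell\le2k-1 \text{ and } |W|-\ell-1\le p.
\end{equation}
The bounds on $t_a$ imply \eqref{eq:window} by definition. Conversely, assume \eqref{eq:window}, and let $a\le p$ be minimal with $t_a(\K)>a+k$. Then $a\geq1$, and Lemma~\ref{lem:HS} gives $t_a(\K)\le a+2k$. A set attaining $t_a(\K)$ therefore violates \eqref{eq:window}.
\end{proof}

\section{Frames, joins and facets}\label{sec:frames}

In this section we fix positive integers $d,e,p$ and a complex $\K$ on a set $V$ of $n\ge1$ elements, and we assume that
\begin{equation}\label{eq:hyp}
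\K \text{ has degree}\le d\qquad\text{and}\qquad t_p(\K)<(e+1)p.
\end{equation}
We also put $\tau=p(2d)^d$.

By the Links Lemma, no minor of $\K$ is a join of $p$ boundaries of $e$-simplices. Frames are approximations to such joins that can be built one factor at a time. For $e=1$, the results of this section are in essence due to Yolov \cite{Yo}, and we follow his approach.

A \Defn{frame} of length $|\omega|=h\ge0$ is a sequence $\omega=((E_1,S_1),\dots,(E_h,S_h))$, where $E_i$ is a missing face of $\K$ and $S_i\subseteq E_i$ has $e+1$ elements, such that
\begin{enumerate}
\item[(F1)] the sets $S_i$ are pairwise disjoint, and $S_j\not\subseteq E_i$ for $j\neq i$;
\item[(F2)] every nonface of $\K$ inside $U_\omega:=E_1\cup\dots\cup E_h$ contains some $S_i$.
\end{enumerate}
The \Defn{residue} $\K_\omega$ is the complex on $V$ whose faces are the sets $C$, disjoint from all $S_i$, such that every nonface of $\K$ inside $C\cup U_\omega$ contains some $S_i$. We have $\emptyset\in\K_\omega\subseteq\K$, and the residue of the empty frame is $\K$.

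\begin{lem}[Extension Lemma]\label{lem:ext}
Let $\omega$ be a frame, let $C\in\K_\omega$, let $T$ be a missing face of $\Lk_C\K_\omega$, and let $S\subseteq T$ have $e+1$ elements. Then $T\cap U_\omega=\emptyset$. Moreover, there is a set $E$ with $T\subseteq E\subseteq T\cup C\cup U_\omega$ such that appending $(E,S)$ to $\omega$ yields a frame $\omega'$ with $C\in\K_{\omega'}$.
\end{lem}

\begin{proof}
Put $X=T\cup C\cup U_\omega$, and call a nonface of $\K$ \emph{new} if it contains no $S_i$. Since $|T|\ge2$, each element of $T$ is a face of $\K_\omega$, so $T$ is disjoint from all $S_i$. As $C\cup T\notin\K_\omega$, the set $X$ contains a new nonface. Let $E$ be a minimal one; it is a missing face of $\K$.

For $u\in T$, the set $(T\setminus u)\cup C\cup U_\omega$ contains no new nonface. Hence $u\notin U_\omega$, and every new nonface inside $X$ contains $u$. In particular $T\subseteq E$.

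Now (F1) holds for $\omega'$, because $S\cap U_\omega=\emptyset$ and $E$ is new. Every nonface inside $C\cup U_{\omega'}=X$ contains $S$ or some $S_i$, and $C\cap S=\emptyset$. This gives both (F2) and $C\in\K_{\omega'}$.
\end{proof}

\begin{lem}[Join Lemma]\label{lem:join}
Every frame has length less than $\tau$. Consequently, summing over all frames,
\[\sum_\omega 2^{d|\omega|}\ \le\ (4n)^{d\tau}.\]
\end{lem}

\begin{proof}
Suppose that $\omega$ has length $h\ge\tau$. Choose a subset $J\subseteq\{1,\dots,h\}$ and elements $u_j\in S_j$, all uniformly and independently at random. Put
\[C=U_\omega\setminus\Big(\bigcup_{j\in J}S_j\ \cup\ \{u_j:j\notin J\}\Big).\]
Call $i$ \emph{good} if $i\in J$ and $E_i\setminus S_i\subseteq C$. The set $E_i$ meets fewer than $d$ of the sets $S_j$ with $j\ne i$, and contains none of them. For each such $j$, the event that $j\notin J$ and $u_j\notin E_i$ has probability at least $1/(2d)$. So $i$ is good with probability at least $(2d)^{-d}$, and some outcome has at least $p$ good indices.

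Fix such an outcome and a set $G$ of $p$ good indices. Put $W=\bigcup_{i\in G}S_i$, and let $F\subseteq W$. If $F\supseteq S_i$ for some $i\in G$, then $F\cup C$ contains $E_i$ and is a nonface. Otherwise $F\cup C$ contains none of $S_1,\dots,S_h$, and it is a face by (F2). Thus $\K[C;W]$ is the join of the boundaries of the simplices $S_i$, $i\in G$. This is a sphere of dimension $|W|-p-1$. The Links Lemma gives $t_p(\K)\ge|W|=(e+1)p$, contradicting \eqref{eq:hyp}.

Finally, there are at most $(2n)^d$ choices for a pair $(E_i,S_i)$. So the sum is at most $\sum_{h<\tau}(4n)^{dh}\le(4n)^{d\tau}$.
\end{proof}

\begin{lem}[Facet Lemma, cf.\ \cite{Yo}]\label{lem:facets}
If $e=1$, then $f(\K)\le(4n)^{d\tau}$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a complex on a set $Z$. For a missing face $T$ of $\Gamma$ and a two-element set $S=\{u,v\}\subseteq T$, put
\[\Gamma\langle T,S\rangle=\{G\subseteq Z\setminus S:\ G\cup(T\setminus u)\in\Gamma\ \text{ and }\ G\cup(T\setminus v)\in\Gamma\}.\]
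We claim that
\begin{equation}\label{eq:facets}
f(\Gamma)\ \le\ 1+\sum_{(T,S)}f(\Gamma\langle T,S\rangle).
\end{equation}
This is clear for $Z=\emptyset$. Otherwise choose $v\in Z$ and put $\Gamma'=\Gamma_{|Z\setminus v}$. The map $F\mapsto F\setminus v$ is injective on the facets of $\Gamma$. Suppose that $F\setminus v$ is not a facet of $\Gamma'$. Then $v\in F$, and $(F\setminus v)\cup u\in\Gamma$ for some $u\notin F$. A missing face $T\subseteq F\cup u$ must contain $S=\{u,v\}$, and $F\setminus v$ belongs to $\Gamma\langle T,S\rangle$. It is a facet there, since every face $G$ of $\Gamma\langle T,S\rangle$ satisfies $G\cup v\in\Gamma$. Therefore
\[f(\Gamma)\le f(\Gamma')+\sum_{(T,S):\,v\in S}f(\Gamma\langle T,S\rangle).\]
The missing faces $T$ of $\Gamma'$ are those of $\Gamma$ that avoid $v$. For these, $\Gamma'\langle T,S\rangle$ is an induced subcomplex of $\Gamma\langle T,S\rangle$, so by (M2) it has no more facets. Now \eqref{eq:facets} follows by induction on $|Z|$.

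Apply \eqref{eq:facets} to $\Gamma=\K_\omega$. For each pair $(T,S)$, the Extension Lemma with $C=\emptyset$ gives a frame $\omega'$ with $U_{\omega'}\setminus U_\omega=T$. Distinct pairs thus give distinct frames. Moreover $\K_\omega\langle T,S\rangle=\K_{\omega'}$: both consist of the sets $G$, disjoint from $S$ and all $S_i$, such that every nonface of $\K$ inside $G\cup U_{\omega'}$ that does not contain $S$ contains some $S_i$.

By downward induction on the length, $f(\K_\omega)$ is at most the number of frames that begin with $\omega$. Take $\omega$ empty and use the Join Lemma.
\end{proof}

\section{Propagation of chordality}\label{sec:prop}

It remains to pass from few facets to a small Leray number. We first show that every minor with homology is witnessed by only $d$ facets.

\begin{lem}[Separation Lemma]\label{lem:sep}
Let $\K$ have degree $\le d$, where $d\ge1$. If $\K[C;W]$ is not acyclic, then $\K$ has facets $F_1,\dots,F_d$, not necessarily distinct, whose intersection contains $C$ and is disjoint from $W$.
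\end{lem}

\begin{proof}
By (M1) and (M2), it suffices to show that a non-acyclic complex $\Gamma$ of degree $\le d$ has $d$ facets with empty intersection. If $d=1$, then $\Gamma$ is a simplex, so $\Gamma=\{\emptyset\}$.

Let $d\ge2$, and let $P$ be any facet of $\Gamma$. By the Links Lemma, some minor $\Gamma'=\Gamma[B;P]$ is not acyclic. No missing face of $\Gamma$ lies inside $P$, so (M1) shows that $\Gamma'$ has degree $\le d-1$. By induction, $\Gamma'$ has $d-1$ facets with empty intersection. By (M2), they are the intersections of $P$ with $d-1$ facets of $\Gamma$. These facets, together with $P$, have empty intersection.
\end{proof}

If deleting a vertex destroys homology, then the link of that vertex has homology one dimension lower. This observation drives the bounds in \cite{DHS} and \cite{CKV}. Our addition is to choose the vertex among $m$ candidates and to protect the other candidates from later deletion. The facets provided by the Separation Lemma then remember every choice.

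\begin{prp}\label{prp:reduction}
Let $\K$ have degree $\le d$, and let $m,K$ be positive integers with $m^K>f(\K)^d$. If $\Ht_j(\K)\ne0$, then some induced subcomplex on fewer than $Km$ elements has homology in a dimension greater than $j-K$.
\end{prp}

\begin{proof}
Let $\X$ be the family of all intersections of $d$ facets of $\K$, with repetitions allowed. For $C,Y\subseteq V$ put
\[\X(C,Y)=\{X\in\X:\ C\subseteq X,\ X\cap Y=\emptyset\}.\]
Call a pair $(C,W)$ of disjoint sets \emph{live} if $\Ht_{j-|C|}(\K[C;W])\neq0$. A triple $(C,Y,W)$ has \emph{level $i$} if $(C,W)$ is live, $Y\subseteq W$, and
\[|C|=i,\qquad |C\cup Y|=im,\qquad |\X(C,Y)|\le f(\K)^d/m^i.\]
The triple $(\emptyset,\emptyset,V)$ has level $0$. For a triple of level $i$, the Separation Lemma gives $\X(C,Y)\ne\emptyset$, and hence $i<K$. Choose a triple of maximal level $i$ and, subject to this, with $|W|$ minimal.

Suppose that $W\setminus Y$ contains a set $Q$ of $m$ elements. For each $v\in Q$, the pair $(C,W\setminus v)$ is not live, by minimality. So $(C\cup v,W\setminus v)$ is live, by \eqref{eq:les}. The $m$ families
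\[\X\big(C\cup v,\ Y\cup(Q\setminus v)\big)=\{X\in\X(C,Y):\ X\cap Q=\{v\}\},\qquad v\in Q,\]
are pairwise disjoint, so one of them has at most $f(\K)^d/m^{i+1}$ members. For the corresponding $v$, the triple $(C\cup v,\,Y\cup(Q\setminus v),\,W\setminus v)$ has level $i+1$, a contradiction.

Hence $|W\setminus Y|<m$, and $|C\cup W|<(i+1)m\le Km$. By the Links Lemma, an induced subcomplex of $\K_{|C\cup W}$ has homology in a dimension at least $j-i>j-K$.
\end{proof}

For real $x\ge1$, put $L_x(\K)=\max\{L(\K_{|W}):|W|\le x\}$. The next theorem says that squaring the number of vertices raises the Leray number by at most a constant.

\begin{thm}\label{thm:square}
For all $d,p\ge1$ there is an integer $c(d,p)$ such that every complex $\K$ of degree $\le d$ with $t_p(\K)<2p$ satisfies
\[L_x(\K)\ \le\ L_{\sqrt x}(\K)+c(d,p)\qquad\text{for all }x\ge1.\]
\end{thm}

\begin{proof}
Put $\tau=p(2d)^d$, $K=8d^2\tau+1$ and $c(d,p)=(2K)^4$. Since $L_x(\K)\le x$, we may assume that $x>(2K)^4$. We may also assume that $L_x(\K)>0$.

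Choose $W$ with $1\le|W|\le x$ and $\Ht_j(\K_{|W})\neq0$, where $j=L_x(\K)-1$. The complex $\K_{|W}$ satisfies \eqref{eq:hyp} with $e=1$. Put $m=\lceil x^{1/4}\rceil$. By the Facet Lemma,
\[f(\K_{|W})^d\le(4x)^{d^2\tau}\le x^{2d^2\tau}<m^K.\]
Moreover $Km\le2Kx^{1/4}\le\sqrt x$. So Proposition~\ref{prp:reduction} gives $L_{\sqrt x}(\K)>L_x(\K)-K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:translate}, we have $t_a(\K)\le a+k$ for all $a\le p$. In particular $L_p(\K)\le k$. Since $p\ge k+1$, we also have $t_{k+1}(\K)\le 2k+1<2(k+1)$. So Theorem~\ref{thm:square} applies with the constant $c_k=c(k+1,k+1)$. Starting from $x=p^{2^s}$ and applying it $s$ times, we obtain
\[L(\K)\le L_p(\K)+c_ks\le k+c_ks.\]
For $\ell\ge L(\K)$, every $\ell$-cycle bounds on its own vertices, and so it has a decomposition.
\end{proof}

\begin{cor}\label{cor:flag}
A flag complex on $n$ vertices without induced $4$-cycles has Leray number $O(\log\log n)$. A hyperbolic right-angled Coxeter group with $n$ Coxeter generators has virtual cohomological dimension $O(\log\log n)$.
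\end{cor}

\begin{proof}
The first statement is the case $k=1$, $p=2$ of Theorem~\ref{thm:main}. The nerve of a hyperbolic right-angled Coxeter group is such a complex. By \cite{CKV}, the virtual cohomological dimension of a Coxeter group is the maximum, over all fields, of the Leray number of its nerve.
\end{proof}

The threshold in Theorem~\ref{thm:main} is tight:

\begin{prp}\label{prp:tight}
Let $1\le p\le k$ and $e=\lfloor k/p\rfloor+1\ge2$. For every $n$, there is a $(k,p)$-chordal complex on $n$ vertices with Leray number $(e-1)\lfloor n/e\rfloor$.
\end{prp}

\begin{proof}
Let the missing faces of $\K$ be $\lfloor n/e\rfloor$ disjoint sets of size $e\le k+1$. An induced subcomplex on the union of $a$ missing faces is a sphere of dimension $(e-1)a-1$. All other induced subcomplexes are cones. This gives the Leray number, and it shows that $t_a(\K)\le ea\le a+k$ for $a\le p$. Now apply Lemma~\ref{lem:translate}.
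\end{proof}

Such joins are also the extremal examples in \cite{ANS} and \cite{DV}. Adding all sets of size $\le k$ as faces changes no homology of induced subcomplexes in dimensions $\ge k$. So for large $n$ the examples can be taken with Stanley--Reisner ideal generated in the single degree $k+1$.

\begin{rem}\label{rem:unbounded}
No bound independent of $n$ is possible in Theorem~\ref{thm:main}. Indeed, for every $p$ there are $(1,p)$-chordal complexes of arbitrarily large Leray number; see \cite{JS} for $p=2$ and \cite{CKV} in general. By Lemma~\ref{lem:translate}, they are $(k,p)$-chordal for all $k$.
\end{rem}

\section{Below the threshold: the slope of the shifts}\label{sec:below}

For $e\ge2$, a complex satisfying \eqref{eq:hyp} can have exponentially many facets, so we count frames instead. Assume \eqref{eq:hyp}, give a frame $\omega$ the weight $2^{d|\omega|}$, and put
\[\psi(C)=\sum_{\omega:\ C\in\K_\omega}2^{d|\omega|}\qquad\text{for }C\subseteq V.\]
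The empty frame shows that $\psi(C)\ge1$ for $C\in\K$. Our use of this potential is modelled on the way Alon, Hanneke, Holzman and Moran \cite{AHHM} use the number of shattered sets.

\begin{lem}\label{lem:drop}
Let $C\in\K$. Every missing face $N$ of $\Lk_C\K$ contains a set $T$ with $1\le|T|\le e$ and $\psi(C\cup T)\le(1-2^{-d})\psi(C)$.
\end{lem}

\begin{proof}
Let $\omega$ be a frame with $C\in\K_\omega$. Since $\K_\omega\subseteq\K$, the set $N$ contains a missing face $T_\omega\ne\emptyset$ of $\Lk_C\K_\omega$. There are fewer than $2^d$ nonempty subsets of $N$. So for one of them, say $T$, the frames with $T_\omega=T$ have total weight greater than $2^{-d}\psi(C)$. These frames do not contribute to $\psi(C\cup T)$, which proves the inequality.

Suppose that $|T|>e$. By the Extension Lemma, each of these frames $\omega$ extends by one term to a frame $\omega'$ with $C\in\K_{\omega'}$. The extensions are distinct, and each has $2^d$ times the weight of the original. Their total weight then exceeds $\psi(C)$, which is absurd.
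\end{proof}

\begin{thm}\label{thm:slope}
Let $\K$ be a complex on $n\geq 1$ elements that satisfies \eqref{eq:hyp}. If $\Ht_{r-1}(\K)\neq0$, then
\[r\ \le\ \Big(1-\frac1e\Big)n+2^dd\tau\ln(4n).\]
\end{thm}

\begin{proof}
Consider the complexes $\Gamma=\Lk_C\K\cap\Lambda$, where $C\in\K$ and $\Lambda$ is a complex of degree $\le e$ on $V\setminus C$. We prove, by induction on the number of faces of $\Gamma$, that for every $r$
\begin{equation}\label{eq:claim}
\Ht_{r-1}(\Gamma)\ne0\quad\Longrightarrow\quad r\le\Big(1-\frac1e\Big)(n-|C|)+2^d\ln\psi(C).
\end{equation}
The theorem follows from the Join Lemma on taking $C=\emptyset$ and $\Lambda=2^V$.

If $\Gamma$ has degree $\le e$, then \eqref{eq:claim} follows from Lemma~\ref{lem:HS}. Otherwise $\Gamma$ has a missing face $N$ with $|N|>e$. All proper subsets of $N$ lie in $\Lambda$, so $N\in\Lambda$, and $N$ is a missing face of $\Lk_C\K$. Let $T$ be given by Lemma~\ref{lem:drop}. It is a proper subset of $N$, so $T\in\Gamma$ and $C\cup T\in\K$. Both
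\[\Gamma-T=\Lk_C\K\cap(\Lambda-T)\qquad\text{and}\qquad\Lk_T\Gamma=\Lk_{C\cup T}\K\cap\Lk_T\Lambda\]
are of the form under consideration, and both have fewer faces than $\Gamma$.

If $\Ht_{r-1}(\Gamma-T)\neq0$, we are done by induction. If not, then $\Ht_{r-|T|-1}(\Lk_T\Gamma)\neq0$ by \eqref{eq:les}. Since $2^d\ln(1-2^{-d})\le-1$, induction gives
\[r-|T|\ \le\ \Big(1-\frac1e\Big)(n-|C|-|T|)+2^d\ln\psi(C)-1.\]
As $|T|/e\le1$, this implies \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
The lower bound is Proposition~\ref{prp:tight}. For the upper bound, note that $k<ep$. By Lemma~\ref{lem:translate}, a $(k,p)$-chordal complex therefore has $t_p\le p+k<(e+1)p$. Apply Theorem~\ref{thm:slope}, with $d=k+1$, to its induced subcomplexes. Since $p\le k$, the error term is $O_k(\log n)$.
\end{proof}

In particular, consider linearly presented squarefree ideals of even degree $d\ge4$, the case in which \cite{DV} left sharpness open. Their largest regularity is $\frac{d-2}{d}\,n+O_d(\log n)$, while the bound of \cite{DV} has leading term $\frac{d-1}{d+1}\,n$.

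\begin{proof}[Proof of Theorem~\ref{thm:shifts}]
After polarization we are dealing with a complex $\K$ that satisfies \eqref{eq:hyp}. By Lemma~\ref{lem:HS} we have $t_a\le da$, so we may assume that $e<d$. We may also assume that some $W$ attains $t_a$. Theorem~\ref{thm:slope}, applied to $\K_{|W}$ with $n=t_a$ and $r=t_a-a$, gives
\[t_a\ \le\ ea+e\,2^dd\tau\ln(4da).\]
If $e=1$, then iterating Theorem~\ref{thm:square} gives
\[t_a-a\ \le\ L_{da}(\K)\ \le\ 2+c(d,p)\lceil\log_2\log_2(da)\rceil.\]
Both bounds have the required form.
\end{proof}

The following consequence answers the question of Dao, Huneke and Schweig, for ideals that need not be squarefree.

\begin{cor}
A monomial ideal $I$ in $n$ variables with property $N_{d,d}$ satisfies $\reg I=O_d(\log\log n)$. For $d\geq2$, there are squarefree monomial ideals with property $N_{d,d-1}$ whose regularity grows linearly in $n$.
\end{cor}

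\begin{proof}
Property $N_{d,d}$ gives $t_d\le2d-1$. Apply Theorem~\ref{thm:shifts} with $e=1$, and recall that the resolution has length at most $n$. The second statement is Proposition~\ref{prp:tight} for $p=k=d-1$, with the modification described after it.
\end{proof}

\begin{cor}[Integrality of the slope]
Consider any family of monomial ideals, generated in degrees $\le d$ and of unbounded projective dimension. Let $T_a$ be the maximum of $t_a$ over the family. Then there is an integer $e$ such that $ea\le T_a\le ea+O(\log a)$ as $a\to\infty$.
\end{cor}

\begin{proof}
We have $a\le T_a\le da$. Let $e$ be the largest integer such that $T_a\ge ea$ for all $a$. Then $T_p<(e+1)p$ for some $p\geq1$, and Theorem~\ref{thm:shifts} applies to every member of the family with the same constant.
\end{proof}

\begin{rem}\label{rem:error}
For each $e$, an unbounded error term is needed in Theorem~\ref{thm:shifts} when $d=2e$ and $p>e$. Take the quadratic ideals of Remark~\ref{rem:unbounded} and replace each variable by its $e$-th power. This multiplies all shifts by $e$. So $t_p\le e(p+1)<(e+1)p$, while $t_a-ea$ is unbounded.
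\end{rem}

The examples of \cite{JS} and \cite{CKV} are not known to come close to our upper bounds. This leaves the following question open.

\begin{problem}
Do there exist $k$, and $(k,k+1)$-chordal complexes on $n\to\infty$ vertices, with Leray number of order $\log\log n$? Can the error term in Theorem~\ref{thm:shifts} be made doubly logarithmic for $e\ge2$ as well?
\end{problem}

\end{document}
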